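\documentclass[preprint,a4paper,11pt]{elsarticle}
\usepackage{fullpage}
\usepackage{mathtools}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}

\newcommand{\Order}{\mathrm{O}}
\newcommand{\dist}{\mathrm{dist}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{claim}[theorem]{Claim}
\newproof{proof}{Proof}
\newcommand{\localqed}{\hfill$\diamond$}

\begin{document}

\journal{arXiv}

\title{Longest Common Subsequence in Polynomial Time and $n^{\varepsilon}$ Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, for every fixed $\varepsilon > 0$, a longest common subsequence of two strings of length $n$
can be found deterministically in polynomial time with $\Order(n^{\varepsilon})$ bits of space.
The best previous space bound for polynomial time was $n/2^{\Theta(\sqrt{\log n})}$.
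We also show that $\Order(n^{2}\log^{2} n)$ time and $\Order(n^{4/5}\log n)$ bits suffice for computing the length.
The same bounds hold for the edit distance.
\end{abstract}

\begin{keyword}
longest common subsequence, edit distance, space-efficient algorithm, Monge matrix
\end{keyword}

\maketitle

\section{Introduction}

A string $Z$ is a \emph{common subsequence} of strings $S$ and $T$ if each of them can be turned into $Z$ by deleting symbols.
For instance, ``pae'' is a common subsequence of ``space'' and ``paper,'' and there is no longer one.
For strings of length $n$, dynamic programming finds a \emph{longest common subsequence}
in $\Order(n^{2})$ time with $\Order(n\log n)$ bits~\cite{WagnerF74,Hirschberg75}.
The exponent of the running time cannot be lowered unless the strong exponential time hypothesis fails~\cite{AbboudBW15,BringmannK15}.
Much less is known about the space.
Savitch's theorem~\cite{Savitch70} brings it down to $\Order(\log^{2} n)$ bits at the price of $n^{\Order(\log n)}$ time.
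Cheng et al.~\cite{ChengJLZ20} gave polynomial-time approximation algorithms with very small space,
and raised the question of exact computation in polynomial time and $\Order(n^{1-\varepsilon})$ space for some $\varepsilon>0$.

Kiyomi, Horiyama, and Otachi~\cite{KiyomiHO21} were the first to go below linear space in polynomial time.
Their algorithm computes the exact length in $\Order(n^{3})$ time with $\Order(n\log^{1.5} n/2^{\sqrt{\log n}})$ bits.
Recently, Chmel et al.~\cite{ChmelDKMR26} obtained a bound of the same form, $n/2^{\Omega(\sqrt{\log n})}$,
in which all but $\Order(\log n)$ bits are catalytic.
As far as we know, the question above has remained open.
Better bounds are known for two related problems.
Matsumoto and Kiyomi~\cite{MatsumotoK26} find a longest increasing subsequence
in polynomial time with $\sqrt{n}/2^{\Omega(\sqrt{\log n})}$ bits.
Chakraborty and Tewari~\cite{ChakrabortyT15} decide \emph{reachability} in directed layered planar graphs
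in polynomial time with $\Order(n^{\varepsilon})$ space.
Our problem, however, asks for a \emph{distance} in an $n\times n$ grid,
on which the shortest path algorithm of Asano and Doerr~\cite{AsanoD11} uses $\Order(n^{1+\varepsilon})$ space.

In this paper, we answer the question affirmatively, and with an arbitrarily small exponent.
All our algorithms are deterministic.
\begin{theorem}
\label{thm:main}
For every fixed $\varepsilon\in(0,1]$, a longest common subsequence of two strings of length~$n$, and in particular its length,
can be computed in $n^{\Order(1/\varepsilon)}$ time with $\Order(n^{\varepsilon})$ bits of space.
\end{theorem}
The polynomial in Theorem~\ref{thm:main} has a large degree.
Our second result improves the time and the space of~\cite{KiyomiHO21} simultaneously, each by a polynomial factor.
Its time exponent matches the conditional lower bound.
\begin{theorem}
\label{thm:fast}
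The length of a longest common subsequence of two strings of length $n$
can be computed in $\Order(n^{2}\log^{2} n)$ time with $\Order(n^{4/5}\log n)$ bits of space.
\end{theorem}

\section{The algorithm}
\label{sec:main}

We work on a RAM with a read-only input and a write-only output, and count only the bits of its working memory.
A \emph{word} consists of $\Order(\log n)$ bits.
Operations on words and comparisons of input symbols take constant time.
Logarithms are binary unless a base is shown.

Following~\cite{KiyomiHO21}, let $\Gamma_{m,n}$ be the directed graph with a vertex $v_{i,j}$
in each \emph{row} $i\in\{0,\dots,m\}$ and \emph{column} $j\in\{0,\dots,n\}$,
and with all edges of the forms
\[
  (v_{i,j},v_{i+1,j}) \ \text{(vertical)}, \qquad
  (v_{i,j},v_{i+1,j+1}) \ \text{(diagonal)}, \qquad
  (v_{i,j},v_{i,j+1}) \ \text{(horizontal)}.
\]
We draw this planar graph with row $0$ at the top and column $0$ on the left.
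For strings $S$ and $T$ of lengths $m$ and $n$,
give weight $1$ to the diagonal edge entering $v_{i,j}$ when $S[i]=T[j]$, and weight $0$ to all other edges.
Call the resulting graph $\Gamma(S,T)$.
\begin{observation}[Folklore]
\label{obs:grid}
The maximum weight of a $v_{0,0}$--$v_{m,n}$ path in $\Gamma(S,T)$ is
the length of a longest common subsequence of $S$ and $T$.
\end{observation}

A matrix $A$ is \emph{Monge} if
\begin{equation}
  A(x',y')-A(x,y') \le A(x',y)-A(x,y) \qquad\text{for all } x\le x' \text{ and } y\le y'.
  \label{eq:monge}
\end{equation}
It is well known that the distances from one row of a grid to another satisfy~\eqref{eq:monge}
wherever they are finite (see, e.g.,~\cite{ApostolicoALM90}).
Indeed, a shortest path from position $x$ to position $y'$ and one from $x'$ to $y$ share a vertex by planarity,
and we can exchange their tails there.
For a vector $f$, we write $f\otimes A$ for the vector with entries $(f\otimes A)(y)=\min_{x}(f(x)+A(x,y))$.

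The idea of the algorithm is as follows.
We pass to a shortest path problem and cut the grid into $k$ horizontal strips.
The distances from the source to the bottom of a strip form the vector $f\otimes A$,
where $f$ lists the distances to its top and $A$ is the distance matrix of the strip.
We cannot store these vectors, so each strip hands its vector to the next one as a \emph{stream}, from left to right.
A strip then has to decide how far to read its input and what to remember.
It turns out that a \emph{rough} estimate of $f$ settles both points,
and that the memory needed depends essentially on the ratio of the rough error to the error we aim at.
We get the rough estimates by a recursive call with lower precision,
and the entries of $A$ by a recursive call on a thinner strip.
The two kinds of calls together reach depth $\Order(\log n/\log k)$, which is constant for $k=n^{\Omega(1)}$.

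Several ingredients have appeared before.
A recursion of constant depth that recomputes answers for subgrids on demand is used in~\cite{AsanoD11,ChakrabortyT15},
and~\cite{ChakrabortyT15} also uses crossing paths to discard vertices.
Refining rough distances is the principle of scaling algorithms~\cite{Gabow85},
and lists of candidates are common in dynamic programming with Monge costs~\cite{GalilG89}.
Our rule for shortening the list combines the removal of nearly equal values, as in smooth histograms~\cite{BravermanO07},
with the merging of summaries of equal rank, as in~\cite{MunroP80}.

We first describe the procedure run by a single strip, which we call a \emph{filter}.
All indices below range over $\{0,\dots,n\}$, and we set $L=\lfloor\log(n+1)\rfloor$.
\begin{lemma}
\label{lem:filter}
Let $f$ be an integer vector, $A$ an integer Monge matrix, and $\eta,\Delta$ positive rationals with $(3L+1)\eta\le\Delta$.
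Suppose that we have oracles for an integer vector $g$ and an integer matrix $\tilde{A}$ such that
\[
  |g(x)-f(x)|\le\Delta \quad\text{and}\quad |\tilde{A}(x,y)-A(x,y)|\le\eta \qquad\text{for all } x,y,
\]
and that each of these numbers fits in a word.
Then there is an algorithm that reads a prefix of $f(0),\dots,f(n)$ once from left to right,
and outputs for $y=0,\dots,n$ in this order an integer within $(3L+1)\eta$ of $(f\otimes A)(y)$.
It makes $\Order(n^{2})$ oracle queries, takes polynomial time otherwise, and uses $\Order((\Delta/\eta)\log n)$ words.
\end{lemma}
\begin{proof}
Let $F(x,y)=f(x)+A(x,y)$ and $f^{*}=f\otimes A$.
We call $x$ \emph{optimal for} $y$ if $F(x,y)=f^{*}(y)$.
The matrix $F$ is Monge. We do not assume that $\tilde{A}$ is.

\paragraph{The algorithm}
We maintain a set of \emph{records} $(x,f(x),\rho)$, initially empty, where $\rho$ is called the \emph{rank}.
There is one round for each $y=0,\dots,n$.
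Round $y$ starts by computing, with two scans over $x$,
\[
  \mu_{y}=\min_{x}\bigl(g(x)+\tilde{A}(x,y)\bigr), \qquad
  r_{y}=\max\{x \mid g(x)+\tilde{A}(x,y)\le\mu_{y}+4\Delta\}.
\]
It updates the running maximum $p_{y}=\max\{r_{0},\dots,r_{y}\}$.
The \emph{key} of a record $(x,f(x),\rho)$ in this round is $\kappa=f(x)+\tilde{A}(x,y)$.
To \emph{clean} the set is to apply the following rules as long as possible.
\begin{description}
  \setlength{\itemsep}{0pt}
  \item[Drop.] Delete a record whose key exceeds $\mu_{y}+11\Delta$.
  \item[Merge.] If two records have the same rank and the same value of $\lfloor\kappa/\eta\rfloor$,
  delete the one with the smaller index $x$, and increase the rank of the other by $1$.
\end{description}
We compute the keys of the stored records and clean the set.
Next we read the entries $f(x)$ with $x\le p_{y}$ that have not been read yet.
After reading each of them, we insert $(x,f(x),0)$ and clean the set.
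Finally, we output the smallest key of a stored record.

The sum of $2^{\rho}$ over the stored records never exceeds the number of entries read.
Hence all ranks are at most $L$.
The next claim says that we read far enough, but not too far.
\begin{claim}
\label{clm:pointer}
We have $|\mu_{y}-f^{*}(y)|\le 2\Delta$.
Every index optimal for $y$ is at most $p_{y}$, and $F(p_{y},y)\le f^{*}(y)+8\Delta$.
\end{claim}
\begin{proof}
The value $g(x)+\tilde{A}(x,y)$ is within $\Delta+\eta\le 2\Delta$ of $F(x,y)$, which gives the first statement.
If $x$ is optimal for $y$, then $g(x)+\tilde{A}(x,y)\le f^{*}(y)+2\Delta\le\mu_{y}+4\Delta$, and so $x\le r_{y}\le p_{y}$.
Choose $y_{0}\le y$ with $p_{y}=r_{y_{0}}$.
Then $F(p_{y},y_{0})\le\mu_{y_{0}}+6\Delta\le f^{*}(y_{0})+8\Delta$.
For $x$ optimal for $y$, inequality~\eqref{eq:monge} now yields
\[
  F(p_{y},y)-f^{*}(y)=F(p_{y},y)-F(x,y)\le F(p_{y},y_{0})-F(x,y_{0})\le 8\Delta,
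\]
as required.
\localqed
\end{proof}

Call a record $(x,f(x),\rho)$ a \emph{witness for} $z$ if $F(x,z)\le f^{*}(z)+3\rho\eta$.
\begin{claim}
\label{clm:witness}
Throughout round $y$, the following holds for every $z\ge y$:
if an index optimal for $z$ has been inserted at some time, then a witness for $z$ is stored.
\end{claim}
\begin{proof}
The record of an optimal index is a witness when it is inserted.
Being a witness does not depend on the round.
It thus suffices to check the two rules in a round $y\le z$.

Suppose that the record of $x$ is dropped. By Claim~\ref{clm:pointer},
\[
  F(x,y)>\mu_{y}+11\Delta-\eta\ge f^{*}(y)+9\Delta-\eta\ge F(p_{y},y)+\Delta-\eta\ge F(p_{y},y)+3L\eta.
\]
Since $x\le p_{y}$ and $y\le z$, inequality~\eqref{eq:monge} gives $F(x,z)>F(p_{y},z)+3L\eta\ge f^{*}(z)+3L\eta$.
So this record was not a witness for $z$.

Suppose that the records of $x<x'$ are merged.
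Their keys differ by less than $\eta$, and hence $F(x',y)-F(x,y)<3\eta$.
By~\eqref{eq:monge}, also $F(x',z)-F(x,z)<3\eta$.
Therefore, if either record was a witness for $z$, then so is the record of $x'$ with its increased rank.
\localqed
\end{proof}

By the two claims, a witness for $y$ is stored at the end of round $y$.
Its key is at most $f^{*}(y)+(3L+1)\eta$, while every key is at least $f^{*}(y)-\eta$.
Thus the output is correct.

\paragraph{Space consumption}
After a cleaning in round $y$, all keys lie in $[\mu_{y}-3\Delta,\,\mu_{y}+11\Delta]$,
and no two records agree in both the rank and $\lfloor\kappa/\eta\rfloor$.
At most $(L+1)(14\Delta/\eta+2)$ records remain, and at most one is added before the next cleaning.
A record and its key take $\Order(1)$ words.

\paragraph{Running time}
There are never more than $n+1$ records, and each application of a rule deletes one.
So a round makes $\Order(n)$ queries and takes polynomial time otherwise.
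\qed
\end{proof}

We can now prove the main lemma. As in~\cite{KiyomiHO21}, it allows general weights.
\begin{lemma}
\label{lem:main}
Let $1\le m\le n$, and let $w\colon E(\Gamma_{m,n})\to\mathbb{Z}\cup\{-\infty\}$ be a weighting
whose values fit in a word and can be computed in $n^{\Order(1)}$ time with $\Order(\log n)$ bits.
For every integer $k$ with $3L+1\le k\le n$,
the maximum weight of a $v_{0,0}$--$v_{m,n}$ path can be computed
in $n^{\Order(\log n/\log k)}$ time with $\Order(k^{4}\log^{3} n)$ bits of space.
\end{lemma}
\begin{proof}
We first pass to a shortest path problem in which the distances between rows are finite,
by the known device of adding expensive reverse edges (see, e.g.,~\cite{CassisKW23}).
Let $W=n^{\Order(1)}$ be a positive integer bounding the absolute values of the finite weights, and let $M=2(m+n)W+1$.
An edge of finite weight $\omega$ gets \emph{cost} $2W-\omega$ if it is diagonal, and $W-\omega$ otherwise.
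An edge of weight $-\infty$ gets cost $M$.
We also add the reverse of each horizontal edge, with cost $M$.
These costs lie in $[0,M]$ and are computed on demand.

A $v_{0,0}$--$v_{m,n}$ path of $\Gamma_{m,n}$ with finite weight $\lambda$ has cost $(m+n)W-\lambda<M$.
Every other $v_{0,0}$--$v_{m,n}$ path of the new graph has cost at least $M$.
Hence the distance from $v_{0,0}$ to $v_{m,n}$ in the new graph determines the answer.

For $a<b$, let $D_{a,b}(x,y)$ be the distance from $v_{a,x}$ to $v_{b,y}$ in the new graph.
It is an integer between $0$ and $U\coloneqq(m+n)M$.
The graph is still planar and has no upward edge.
Thus $D_{a,b}$ is Monge, and
\begin{equation}
  D_{a,c}(x,\cdot)=D_{a,b}(x,\cdot)\otimes D_{b,c} \qquad\text{for } a<b<c.
  \label{eq:compose}
\end{equation}

\paragraph{The algorithm}
The procedure $\textsc{Estimate}(a,b,x,y,e)$ in Algorithm~\ref{alg:estimate}
approximates $D_{a,b}(x,y)$ with additive error $k^{e}$, where the integer $e$ may be negative.
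It splits the rows $a,\dots,b$ into at most $k$ strips and connects one filter for each strip but the first.
The vectors and matrices in the procedure are never stored.
A query to an oracle is answered by a fresh recursive call.
When a filter needs the next entry of its input, it is suspended until its predecessor has produced that entry.
The first stream $f_{1}$ only needs a counter.

\begin{algorithm}[htb]
  \caption{The procedure used for Lemma~\ref{lem:main}.}
  \label{alg:estimate}
  \begin{algorithmic}[1]
    \Procedure{Estimate}{$a,b,x,y,e$}
      \If{$k^{e}\ge U$} \Return $0$ \EndIf
      \If{$b=a+1$} \Return $D_{a,b}(x,y)$, computed directly \EndIf
      \State Choose $a=a_{0}<\dots<a_{q}=b$ with $q\le k$ and $a_{i}-a_{i-1}\le\lceil(b-a)/k\rceil$.
      \State $\eta\coloneqq k^{e-2}$, \quad $\Delta\coloneqq 2k^{e+1}$
      \State Let $f_{1}$ be the stream with $f_{1}(z)=\textsc{Estimate}(a,a_{1},x,z,e-2)$.
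      \For{$i=2,\dots,q$}
        \State Define the oracle $g_{i}(z)=\textsc{Estimate}(a,a_{i-1},x,z,e+1)$.
        \State Define the oracle $\tilde{A}_{i}(z,z')=\textsc{Estimate}(a_{i-1},a_{i},z,z',e-2)$.
        \State Let $f_{i}$ be the output stream of a filter run on $f_{i-1}$ with $g_{i}$, $\tilde{A}_{i}$, $\eta$, $\Delta$.
      \EndFor
      \State Request $f_{q}(0),\dots,f_{q}(y)$ in turn, and \Return $f_{q}(y)$.
    \EndProcedure
  \end{algorithmic}
\end{algorithm}

In the case $b=a+1$, a shortest path goes straight along row $a$, takes one of the $2n+1$ edges to row $b$, and goes straight along row $b$.
We try all these edges in polynomial time with $\Order(\log n)$ bits.

We run $\textsc{Estimate}(0,m,0,n,-1)$.
\begin{claim}
\label{clm:depth}
The recursion has depth $\Order(\log n/\log k)$.
\end{claim}
\begin{proof}
Assign to a call the integer
\[
  \Phi=3\lceil\log_{k}(b-a)\rceil+\bigl(\lceil\log_{k}U\rceil-e\bigr).
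\]
A call that makes further calls has $k^{e}<U$, and thus $\Phi>0$.
In a call for $g_{i}$, the first term does not increase and the second decreases by $1$.
In a call for $f_{1}$ or $\tilde{A}_{i}$, the second term increases by $2$.
The first term then decreases by at least $3$, because $2\le b-a\le k^{t}$ implies $\lceil(b-a)/k\rceil\le k^{t-1}$.
So $\Phi$ decreases with every call. Its initial value is $\Order(\log n/\log k)$.
\localqed
\end{proof}

\begin{claim}
\label{clm:error}
Every call returns an integer within $k^{e}$ of $D_{a,b}(x,y)$.
\end{claim}
\begin{proof}
We use induction from the leaves of the recursion tree, where the statement is clear.
For an inner node, we show by induction on $i$ that
\begin{equation}
  |f_{i}(z)-D_{a,a_{i}}(x,z)|\le ik\eta \qquad\text{for all } z.
  \label{eq:error}
\end{equation}
This suffices since $qk\eta\le k^{2}\eta=k^{e}$.

For $i=1$ the error is at most $\eta$. Let $i\ge 2$.
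The vectors $g_{i}$ and $f_{i-1}$ approximate $D_{a,a_{i-1}}(x,\cdot)$ with errors at most $k^{e+1}$ and $k^{e}$, respectively.
Hence they differ by at most $\Delta$ in each entry.
The oracle $\tilde{A}_{i}$ approximates the Monge matrix $A=D_{a_{i-1},a_{i}}$ with error at most $\eta$,
and $(3L+1)\eta\le k\eta\le\Delta$.
By Lemma~\ref{lem:filter}, $f_{i}$ is within $k\eta$ of $f_{i-1}\otimes A$ in each entry.
By~\eqref{eq:compose} and~\eqref{eq:error} for $i-1$,
the latter is within $(i-1)k\eta$ of $D_{a,a_{i}}(x,\cdot)$. This proves~\eqref{eq:error}.
\localqed
\end{proof}

In particular, the initial call returns an integer within $1/k<1$ of the integer $D_{0,m}(0,n)$, that is, the exact distance.

\paragraph{Space consumption}
By Claim~\ref{clm:depth}, $|e|=\Order(\log n/\log k)$ in every call, so $\eta$ and $\Delta$ fit in a word.
By Claim~\ref{clm:error} and~\eqref{eq:error}, all returned values and stream entries lie in $[-U,2U]$.
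A call holds fewer than $k$ filters with $\Delta/\eta=2k^{3}$,
and these take $\Order(k^{4}\log n)$ words, or $\Order(k^{4}\log^{2} n)$ bits, together.
A call has at most one unfinished child at any time.
Claim~\ref{clm:depth} therefore bounds the total by $\Order(k^{4}\log^{3} n)$ bits.

\paragraph{Running time}
A call has $\Order(kn^{2})=\Order(n^{3})$ children and spends polynomial time outside them.
By Claim~\ref{clm:depth}, the total time is $n^{\Order(\log n/\log k)}$.
\qed
\end{proof}

To obtain Theorem~\ref{thm:main}, take $k=\lceil n^{\varepsilon/5}\rceil$, which is admissible for all sufficiently large $n$.
Observation~\ref{obs:grid} and Lemma~\ref{lem:main} give the length within the stated bounds.
They also give the length for any pair of suffixes of $S$ and $T$, if we set the weights involving the other symbols to $0$.
To print a longest common subsequence, we start with the whole strings and repeat the following until one suffix is empty.
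If the first symbols agree, we print this symbol and remove it from both.
Otherwise, we remove one of the two first symbols whose removal preserves the length.
This takes $\Order(n)$ length computations.

\section{The near-quadratic-time algorithm}
\label{sec:fast}

In this section, the horizontal and vertical edges of $\Gamma_{n,n}$ have cost $1$,
each diagonal edge has a cost in $\{0,1,2\}$, and there are no reverse edges.
We write $\dist(u,v)$ for the distance from $u$ to $v$, which may be $\infty$.
If matching symbols cost $0$ and mismatching symbols cost $2$,
then $\dist(v_{0,0},v_{n,n})$ is $2n$ minus twice the length of a longest common subsequence.

\begin{observation}[Folklore]
\label{obs:lipschitz}
If $v$ and $v'$ are neighbors in a row or in a column and both are reachable from $u$, then $|\dist(u,v)-\dist(u,v')|\le 1$.
\end{observation}
\begin{proof}
By symmetry, let $v=v_{i,j}$ and $v'=v_{i,j+1}$. Clearly $\dist(u,v')\le\dist(u,v)+1$.
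Conversely, let $v_{i',j}$ be the last vertex in column $j$ of a shortest $u$--$v'$ path.
The rest of that path costs at least $i-i'-1$, whereas going straight down to $v$ costs $i-i'$.
\qed
\end{proof}

By a \emph{sweep} we mean the usual dynamic programming, which visits a part of the grid column by column and keeps two columns.
A forward sweep starts from a set of \emph{sources} $(u,c)$
and finds for each vertex $v$ the minimum of $c+\dist(u,v)$ over the sources.
A backward sweep finds the distances to a given vertex.

We again connect strips by streams, but this time the streams are exact and there is no recursion on the precision.
The rough estimates come from storing only a sample of the table, an idea familiar from approximation in small space~\cite{SaksS13,ChengJLZ20}.
To save time, a strip keeps its records on a shortest path across the strip, and moves this path from left to right.
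Each step then sweeps only the area between two consecutive paths.
We find the paths by combining Hirschberg's method~\cite{Hirschberg75}
with divide and conquer on noncrossing shortest paths, as used by Maes~\cite{Maes90}.
Theorem~\ref{thm:fast} is a special case of the next lemma.

\begin{lemma}
\label{lem:fast}
If the costs of the diagonal edges are available in constant time,
then $\dist(v_{0,0},v_{n,n})$ can be computed in $\Order(n^{2}\log^{2} n)$ time with $\Order(n^{4/5})$ words.
\end{lemma}
\begin{proof}
We may assume that $n=k^{5}$ for an integer $k\ge 2$.
Otherwise we implicitly enlarge the grid to the next such size,
giving cost $0$ to the new edges $(v_{i,i},v_{i+1,i+1})$ and cost $2$ to the other new diagonal edges.
This increases $n$ by at most a constant factor.
It preserves the answer, as $\dist(v_{0,0},v_{i+1,i+1})=\dist(v_{0,0},v_{i,i})$ for each such new edge by Observation~\ref{obs:lipschitz}.
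Set
\[
  h=k^{4},\qquad \delta=k^{3},\qquad \beta=k^{2}.
\]
For $1\le i\le k$, \emph{strip} $i$ consists of the rows $(i-1)h,\dots,ih$.
Let $f_{i}(y)=\dist(v_{0,0},v_{ih,y})$. We know that $f_{0}(y)=y$, and we want $f_{k}(n)$.
When a strip is fixed, $s_{x}$ and $t_{y}$ denote the vertices of its top and bottom rows in columns $x$ and $y$,
and $D(x,y)=\dist(s_{x},t_{y})$.
The matrix $D$ satisfies~\eqref{eq:monge} for $x\le x'\le y\le y'$.

\paragraph{Rough estimates}
Let $g_{0}=f_{0}$.
For $i=1,\dots,k$, we sweep strip $i$ from the sources $(s_{x},g_{i-1}(x))$ and store
\[
  g_{i}(y)=\min_{x\le y}\bigl(g_{i-1}(x)+D(x,y)\bigr) \qquad\text{for the multiples $y$ of $\beta$}.
\]
The other values are defined by $g_{i}(y+j)=g_{i}(y)+j$ for such $y$ and $0<j<\beta$.
By Observation~\ref{obs:lipschitz}, this extension never underestimates $f_{i}$ and adds at most $2\beta$ to the error.
By induction on $i$,
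\begin{equation}
  f_{i}(y)\le g_{i}(y)\le f_{i}(y)+2i\beta\le f_{i}(y)+2\delta \qquad\text{for all } y.
  \label{eq:rough}
\end{equation}

We now fix a strip $i$ and write $f,g,f',g'$ for $f_{i-1},g_{i-1},f_{i},g_{i}$.
We call $x$ \emph{optimal for} $z$ if $f(x)+D(x,z)=f'(z)$.
For each multiple $y$ of $\delta$ (which is also a multiple of $\beta$), let
\[
  r(y)=\max\{x\le y \mid g(x)+D(x,y)\le g'(y)+2\delta\}.
\]
\begin{claim}
\label{clm:guide}
Let $y\le y'$ be multiples of $\delta$. Then
\begin{enumerate}
  \setlength{\itemsep}{0pt}
  \item[(a)] $f(r(y))+D(r(y),y)\le f'(y)+4\delta$;
  \item[(b)] for each $z\le y$, some $x\le r(y)$ is optimal for $z$;
  \item[(c)] $r(y)\le r(y')$.
\end{enumerate}
\end{claim}
\begin{proof}
Part (a) is immediate from~\eqref{eq:rough}.

For (b), let $x$ be optimal for $y$ and $x'$ optimal for $z$.
By~\eqref{eq:rough}, $g(x)+D(x,y)\le f'(y)+2\delta\le g'(y)+2\delta$, and so $x\le r(y)$.
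If $x'\le x$, we are done.
Otherwise $x<x'\le z\le y$, and~\eqref{eq:monge} shows that $x$ is optimal for $z$ as well.

For (c), put $G(x,z)=g(x)+D(x,z)$ and choose $x$ with $G(x,y')=g'(y')$.
Then $x\le r(y')$, so we may assume $x<r(y)$. By~\eqref{eq:monge},
$G(r(y),y')-g'(y')\le G(r(y),y)-G(x,y)\le 2\delta$. Hence $r(y)\le r(y')$.
\localqed
\end{proof}

\paragraph{Paths across a strip}
Order the three directions of edges in any fixed way.
For $v$ reachable from $u$, let $P(u,v)$ be the shortest $u$--$v$ path with the lexicographically smallest sequence of directions.
We call such paths \emph{canonical}. Every subpath of a canonical path is canonical.

A \emph{fence} is a path $P(s_{x},t_{y})$ with $x\le y$, and $(x,y)$ is its \emph{position}.
It meets each row of the strip in an interval, so it can be written down in $\Order(h)$ words.
Every other vertex of the strip is to its \emph{left} or to its \emph{right}, and no edge joins the two sides.
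If neither end of a canonical path is to the right of a fence $Q$, then none of its vertices is.
Otherwise it would leave $Q$ at some $u$ and return at some $v$, although both paths contain $P(u,v)$.
The same holds for the left side.

Let $P$ and $Q$ be fences at positions $(x,y)$ and $(x',y')$ with $x\le x'$ and $y\le y'$.
Let $R(P,Q)$ be the set of vertices of the strip that are neither to the left of $P$ nor to the right of $Q$.
By the above, $R(P,Q)$ contains every canonical path whose ends it contains, including $P$ and $Q$.
Thus a sweep restricted to $R(P,Q)$ computes true distances.
The set meets consecutive columns in nonempty intervals with nondecreasing ends, which can be read off from $P$ and $Q$ with two pointers.
Hence the sweep takes $\Order(|R(P,Q)|)$ time and $\Order(h)$ words.
Moreover, if $P_{0},\dots,P_{J}$ are fences with $J=\Order(k^{2})$ whose positions are nondecreasing in both coordinates,
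then counting row by row gives
\begin{equation}
  \sum_{j=1}^{J}|R(P_{j-1},P_{j})|\le (h+1)(n+1)+\sum_{j=1}^{J-1}|P_{j}|=\Order(nh),
  \label{eq:area}
\end{equation}
where $|P_{j}|\le n+h+1$ is the number of vertices of $P_{j}$.

\begin{claim}
\label{clm:fences}
Given $\Order(k^{2})$ positions that are nondecreasing in both coordinates,
we can generate their fences in order in $\Order(nh\log^{2} n)$ total time with $\Order(h)$ words.
Only $\Order(k^{2}\log n)$ of these words have to be kept from one fence to the next.
All values $r(y)$ can also be computed in $\Order(nh\log^{2} n)$ time with $\Order(h)$ words.
\end{claim}
\begin{proof}
Let $R$ be a set $R(P,Q)$ or a rectangle in the strip.
We first show how to find a path $P(u,v)$ with $u,v\in R$ in $\Order(|R|\log n)$ time with $\Order(h)$ words.
This is trivial if $u$ and $v$ are in the same row.
Otherwise, split the rows from $u$ to $v$ into two halves,
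and sweep backward from $v$ over the part of $R$ in the bounding box of $u$ and $v$.
Each vertex that reaches $v$ selects its first outgoing edge that starts a shortest path to $v$.
Each such vertex in the upper half also remembers the edge by which the selected edges lead it into the lower half.
At $u$, this gives the edge $(u',v')$ of $P(u,v)$ between the halves.
We recurse on $(u,u')$ and $(v',v)$.
There are $\Order(\log n)$ levels, and the subproblems of a level occupy disjoint rows, which gives the bound.

The \emph{skeleton} of a fence consists of its ends and its first vertex in every $\beta$th row.
It takes $\Order(h/\beta)=\Order(k^{2})$ words.
The subpaths between consecutive skeleton vertices are canonical, and their bounding boxes have total size $\Order(\beta n)$.
So a fence can be restored from its skeleton in $\Order(\beta n\log n)$ time.

To generate $P_{0},\dots,P_{J}$, we compute $P_{0}$ and $P_{J}$ in the whole strip, and report them first and last.
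The fences strictly between known fences $P_{a}$ and $P_{b}$, where $b-a\ge 2$, are generated as follows.
For $c=\lfloor(a+b)/2\rfloor$, compute $P_{c}$ inside $R(P_{a},P_{b})$, recurse on $(a,c)$, report $P_{c}$, and recurse on $(c,b)$.
The stack holds $\Order(\log n)$ skeletons, and a fence is restored whenever it is needed.
By~\eqref{eq:area}, each of the $\Order(\log n)$ levels takes $\Order(nh\log n)$ time.
The $\Order(J)$ restorations take $\Order(k^{2}\beta n\log n)=\Order(nh\log n)$ time in total.

To compute $r$, we run this procedure on the positions $(r(j\delta),j\delta)$ for $0\le j\le k^{2}$,
and determine each position just before its fence.
We have $r(0)=0$, and a backward sweep of the strip from $t_{n}$ finds $r(n)$.
By Claim~\ref{clm:guide}(c), $r(c\delta)$ lies between $r(a\delta)$ and $r(b\delta)$.
A backward sweep of $R(P_{a},P_{b})$ from $t_{c\delta}$ lists $D(x,c\delta)$ for all $x$ in this range, and thus finds $r(c\delta)$.
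\localqed
\end{proof}

\paragraph{The algorithm}
We first build a list of positions $(p_{0},y_{0}),\dots,(p_{J},y_{J})$ that starts at $(0,0)$ and ends at $(r(n),n)$.
To get from $(r(y),y)$ to $(r(y+\delta),y+\delta)$,
we raise the first coordinate to $\min\{y,r(y+\delta)\}$ in the fewest steps of size at most $\delta$,
and then move to $(r(y+\delta),y+\delta)$ in one step.
Then $J=\Order(n/\delta)=\Order(k^{2})$, we have $p_{j}\le y_{j}$, and each coordinate grows by at most $\delta$ in a step.
Furthermore,
\begin{equation}
  p_{j}=r(y_{j}) \ \text{ if } y_{j}>y_{j-1}, \qquad\text{and}\qquad p_{j}\le r(y_{j}+\delta) \ \text{ if } y_{j}<n.
  \label{eq:schedule}
\end{equation}
Let $P_{j}$ be the fence at $(p_{j},y_{j})$.

The strip reads $f$ and outputs $f'$ from left to right, maintaining a set $K_{j}$ of sources on $P_{j}$.
It begins by reading $f(0)$, setting $K_{0}=\{(s_{0},f(0))\}$, and outputting $f'(0)=f(0)+h$.
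Step $j$, for $1\le j\le J$, is as follows.
\begin{enumerate}
  \setlength{\itemsep}{0pt}
  \item Read $f(x)$ for $p_{j-1}<x\le p_{j}$, and then generate $P_{j}$ by Claim~\ref{clm:fences}.
  \item Sweep $R(P_{j-1},P_{j})$ from the sources in $K_{j-1}$ and the sources $(s_{x},f(x))$ just read.
  Let $\ell(v)$ be the value obtained at $v$.
  \item Output $\ell(t_{z})$ for $y_{j-1}<z\le y_{j}$.
  \item For $v\in P_{j}$, let $\psi(v)=\ell(v)+\dist(v,t_{y_{j}})$.
  For each value of $\psi$ that is at most $g'(y_{j})+6\delta$,
  take the first vertex $u$ of $P_{j}$ with this value and put $(u,\ell(u))$ into $K_{j}$.
\end{enumerate}
Items 3 and 4 are carried out during the sweep.
This is possible because the sweep meets the vertices of each fence in their order on the fence,
$\dist(v,t_{y_{j}})$ is the remaining cost of $P_{j}$, and $\psi$ is nonincreasing along $P_{j}$.

By induction, every source $(u,c)$ satisfies $c\ge\dist(v_{0,0},u)$, and so $\ell(v)\ge\dist(v_{0,0},v)$.
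In particular, $\psi(v)\ge f'(y_{j})\ge g'(y_{j})-2\delta$ by~\eqref{eq:rough}.
As the finite values of $\psi$ are integers, we get $|K_{j}|\le 8\delta+1$.
It remains to see that these few sources suffice.
Say that a source $(u,c)$ \emph{serves} $z$ if $c+\dist(u,t_{z})=f'(z)$.
\begin{claim}
\label{clm:exact}
Step $j$ outputs $f'(z)$ for $y_{j-1}<z\le y_{j}$.
Moreover, if $z>y_{j}$ and some $x\le p_{j}$ is optimal for $z$, then a source in $K_{j}$ serves $z$.
\end{claim}
\begin{proof}
The second statement holds for $j=0$. Let $j\ge 1$ and assume it for $j-1$.
Consider $z>y_{j-1}$ with an optimal index $x\le p_{j}$.
Some source of step $j$ serves $z$: a member of $K_{j-1}$ if $x\le p_{j-1}$, and $(s_{x},f(x))$ otherwise.
By~\eqref{eq:schedule} and Claim~\ref{clm:guide}(b), this applies to every $z$ with $y_{j-1}<z\le y_{j}$.
For such $z$ we have $t_{z}\in R(P_{j-1},P_{j})$, and hence $\ell(t_{z})=f'(z)$.

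Now let $z>y_{j}$.
A shortest path from the serving source to $t_{z}$ meets $P_{j}$ at some vertex $v$, and then
$\ell(v)+\dist(v,t_{z})=f'(z)$.
Put $\hat{y}=y_{j}+\delta$, $\hat{x}=r(\hat{y})$, and $\hat{z}=\min\{z,\hat{y}\}$. We show that
\begin{equation}
  \ell(v)+\dist(v,t_{\hat{z}})\le f'(\hat{z})+4\delta.
  \label{eq:near}
\end{equation}
This is clear if $\hat{z}=z$, so let $z>\hat{y}$.
By~\eqref{eq:schedule}, $v$ is not to the right of the fence at $(\hat{x},\hat{y})$, while $t_{z}$ is.
Thus a shortest $v$--$t_{z}$ path meets this fence.
Exchanging the tails gives $\dist(v,t_{\hat{y}})+D(\hat{x},z)\le\dist(v,t_{z})+D(\hat{x},\hat{y})$.
With Claim~\ref{clm:guide}(a), we obtain
\[
  \ell(v)+\dist(v,t_{\hat{y}})\le f'(z)-D(\hat{x},z)+D(\hat{x},\hat{y})\le f(\hat{x})+D(\hat{x},\hat{y})\le f'(\hat{y})+4\delta,
\]
which is~\eqref{eq:near}.

We have $0\le\hat{z}-y_{j}\le\delta$, and $t_{y_{j}}$ is reachable from $v$.
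Applying Observation~\ref{obs:lipschitz} to both sides of~\eqref{eq:near}
gives $\psi(v)\le f'(y_{j})+6\delta\le g'(y_{j})+6\delta$.
So $K_{j}$ contains a source $(u,\ell(u))$ such that $\psi(u)=\psi(v)$ and $u$ is not after $v$ on $P_{j}$.
Since $P_{j}$ is a shortest path, this means $\ell(u)+\dist(u,v)=\ell(v)$.
Hence this source serves $z$.
\localqed
\end{proof}

The whole algorithm first computes the rough estimates and the lists of positions, one strip at a time.
It then requests $f_{k}(0),\dots,f_{k}(n)$ from strip $k$.
Each strip keeps its output in a buffer, and performs steps only while a value is requested and this buffer is empty.
In a step, strip $i$ first collects the at most $\delta$ values it has to read by requesting them from strip $i-1$
(or from $f_{0}(x)=x$ if $i=1$).
The rest of the step runs without interruption.

\paragraph{Space consumption}
Outside the uninterrupted part of a step, a strip keeps $\Order(n/\beta)$ rough estimates,
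$\Order(\delta)$ words for $K_{j}$ and the buffers,
and $\Order(k^{2}\log n)$ words for its positions, the skeleton of its current fence, and the stack of Claim~\ref{clm:fences}.
This is $\Order(k^{3})$ words per strip.
The uninterrupted parts and the preprocessing share one area of $\Order(h)$ words.
The total is $\Order(k\cdot k^{3}+h)=\Order(n^{4/5})$ words.

\paragraph{Running time}
For one strip, the rough estimates take $\Order(nh)$ time,
the values of $r$ and the fences take $\Order(nh\log^{2} n)$ time by Claim~\ref{clm:fences},
and the sweeps of all steps take $\Order(nh)$ time by~\eqref{eq:area}.
Restoring $P_{j-1}$ in each step adds $\Order(nh\log n)$ in total.
Since $kh=n$, the $k$ strips take $\Order(n^{2}\log^{2} n)$ time.
\qed
\end{proof}

\section{Concluding Remarks}

We have shown that $\Order(n^{\varepsilon})$ bits suffice for finding a longest common subsequence in polynomial time,
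and that its length can be computed with truly sublinear space in near-quadratic time.
We do not know whether $n^{\mathrm{o}(1)}$ space suffices for polynomial time,
or whether the degree of the polynomial in Theorem~\ref{thm:main} can be made independent of $\varepsilon$.
With weights in $\{0,-\infty\}$, Lemma~\ref{lem:main} covers the reachability problem of~\cite{ChakrabortyT15},
so either improvement of the lemma would improve their result too.

The two lemmas apply to other problems.
With cost $0$ for matching and cost $1$ for mismatching symbols, $\dist(v_{0,0},v_{n,n})$ is the edit distance,
which therefore obeys the bounds of both theorems.
After negating the costs, Lemma~\ref{lem:main} also gives polynomial time and $\Order(n^{\varepsilon})$ bits
for weighted edit distance (the minimum cost of an alignment) and for dynamic time warping,
provided that the costs are polynomially bounded integers computable in logarithmic space.

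Finally, consider a sequence $a_{1},\dots,a_{n}$.
Give weight $1$ to the diagonal edge entering $v_{i,j}$ if exactly $j-1$ entries are smaller than $a_{i}$, and weight $0$ to all other edges.
The maximum weight of a path is then the length of a longest strictly increasing subsequence.
Hence this length can be computed in polynomial time with $\Order(n^{\varepsilon})$ bits as well.
This improves the space bound of~\cite{MatsumotoK26}, although with a larger polynomial running time.

\end{document}
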